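\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}
\def\bfk{{\mathbf k}}
\def\bfn{{\mathbf n}}
\def\bfu{{\mathbf u}}
\def\bfx{{\mathbf x}}
\def\bfy{{\mathbf y}}
\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol \alpha}}
\def\bfxi{{\boldsymbol \xi}}
\def\calA{{\mathcal A}}
\def\calB{{\mathcal B}}
\def\calF{{\mathcal F}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\nm}[1]{\llbracket #1\rrbracket}

\begin{document}
\title[Paucity in many variables]{Paucity problems in a number of variables proportional to the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be large and $s\le k/250$. We show that almost all solutions of
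\[
x_1^k+\ldots+x_s^k=y_1^k+\ldots+y_s^k
\]
in smooth numbers are diagonal, with a power saving. It follows that the number of integers up to $N$ that are sums of $s$ positive $k$-th powers has order $N^{s/k}$. We prove a corresponding theorem for every system of such equations with distinct exponents. When the exponents are in arithmetic progression, $s$ may be a fixed positive multiple of the total degree, which is best possible apart from the constant.
\end{abstract}
\maketitle

\section{Introduction}
Let $1\le k_1<\ldots<k_t$ be integers with sum $K$, and consider the system
\begin{equation}\label{1.1}
x_1^{k_j}+\ldots+x_s^{k_j}=y_1^{k_j}+\ldots+y_s^{k_j}\quad(1\le j\le t).
\end{equation}
A solution is \emph{diagonal} when $\bfx$ is a permutation of $\bfy$. If the variables are positive integers not exceeding $X$, there are about $s!X^s$ diagonal solutions, while Cauchy's inequality supplies $\gg X^{2s-K}$ solutions in all. Thus the diagonal solutions cannot dominate when $s>K$, and it is natural to expect that they do so whenever $s<K$.

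Published paucity theorems reach only a small part of this range. The case $s=t+1$ was treated by Vaughan and Wooley \cite{VW1997} for Vinogradov's system, by Br\"udern and Robert \cite{BR2012} for consecutive odd exponents (see also \cite{Woo2026a}), and by Wooley \cite{Woo2021} for Vinogradov systems lacking one equation of large degree. The last section of \cite{Woo2021} asks what can be done when several equations are deleted, and when there are more than $t+1$ pairs of variables. The determinant method gives an answer when the degrees are very large. For a single equation of degree $k$, the work of Salberger and Wooley \cite{SW2010} allows $s$ to be of order $\log k/\log\log k$. In this paper we reach a fixed multiple of $k$, and obtain a similar range for systems, at the price of restricting the variables to a set of positive density.

Write $\calA(X,R)$ for the set of positive integers up to $X$ having no prime factor exceeding $R$. For fixed $\eta>0$, the set $\calA(X,X^\eta)$ has $\gg X$ elements. Let $S_s(X,R)$ be the number of solutions of \eqref{1.1} with all variables in $\calA(X,R)$, and let $N_s(X,R)$ be the number of these that are not diagonal. Finally, put
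\begin{equation}\label{1.2}
K^*=\max_{1\le r\le t}\,rk_{t+1-r}.
\end{equation}
Since $k_{t+1-r}\le K^*/r$, one has $K/(1+\log t)\le K^*\le K$.

\begin{theorem}\label{theorem1.1}
There is an absolute constant $c>0$ with the following property. Whenever $1\le s\le cK^*$, there are positive numbers $\eta$ and $\sigma$, depending only on $\bfk$, such that for $R\le X^\eta$ one has
\begin{equation}\label{1.3}
N_s(X,R)\ll X^{s-\sigma}.
\end{equation}
In particular, one has $S_s(X,R)=s!\,|\calA(X,R)|^s+O(X^{s-\sigma})$.
\end{theorem}

We deduce this from a version with an explicit constant, which we have not tried to optimise.

\begin{theorem}\label{theorem1.2}
There is an absolute constant $k_0$ such that the conclusions of Theorem \ref{theorem1.1} hold whenever $k_1\ge\max\{k_0,8t\}$ and $1\le s\le tk_1/250$.
\end{theorem}

For many systems these theorems locate the end of the paucity range up to a constant factor. The next statement covers single equations, pairs of equations, Vinogradov systems with any initial run of equations deleted, and the system of Br\"udern and Robert.

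\begin{corollary}\label{corollary1.3}
Suppose that $k_1,\ldots,k_t$ are in arithmetic progression, and that $R=X^\eta$ with $\eta>0$ small enough. Then $N_s(X,R)=o(S_s(X,R))$ for $s\le cK/2$, whereas $N_s(X,R)\sim S_s(X,R)$ for $s>K$.
\end{corollary}

There are also consequences in which smooth numbers do not appear. Erd\H{o}s and Graham \cite{EG1980} ask whether, for $s<k$, there are $\gg N^{s/k}$ integers up to $N$ that are sums of $s$ $k$-th powers. The case $s=2$ is due to Erd\H{o}s and Mahler \cite{EM1938}, and \cite{SW2010} gives the logarithmic range mentioned above. We answer the question for a positive proportion of the values of $s$.

\begin{corollary}\label{corollary1.4}
Suppose that $k\ge k_0$ and $1\le s\le k/250$. Then the number of integers up to $N$ that are sums of $s$ positive $k$-th powers is $\asymp N^{s/k}$. More generally, when $1\le s\le cK^*$, the number of distinct vectors
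\[
\bigl(x_1^{k_j}+\ldots+x_s^{k_j}\bigr)_{1\le j\le t},
\]
with $1\le x_i\le X$, is $\asymp X^s$.
\end{corollary}

Earlier mean value estimates give upper bounds of roughly diagonal size, though not paucity. For arbitrary exponents, the bound $O(X^{s+\eps})$ for the number of solutions of \eqref{1.1} holds when $s\le t(t+1)/2$ by \cite[Corollary 1.2]{Woo2019}. It holds up to $s=K$ for Vinogradov's system \cite{BDG2016,Woo2019}, and for that system without its linear equation \cite{Woo2026b}. For one equation in smooth numbers, the iterative methods of Vaughan \cite{Vau1989} and Wooley \cite{Woo1992,Woo1994} yield exponents that exceed $s$ only slightly when $s$ is small compared with $\sqrt k$. Recently Chow and Dietmann \cite{CD2026} used smooth numbers to prove that $G(k)\ll k$ in Waring's problem. Their mean value estimate concerns moments beyond the diagonal range, and is not used here.

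Our proof starts from the observation behind \cite{Vau1989,Woo1992}: if most of the variables in \eqref{1.1} are divisible by $d$, then the others satisfy congruences modulo $d^{k_1}$. We use it twice. First we bound $S_s(X,R)$ by $X^{s+\eps}$. To do so, we arrange the terms of the exponential sum in a matrix according to their residues to two moduli, and bound a Schatten norm of that matrix. The congruences let us enlarge the two moduli in turn. This alternation is reminiscent of efficient congruencing \cite{Woo2019}, and the matrix norms are those used in the theory of non-commutative $\Lambda(p)$-sets \cite{Har1999}.

The second step passes from this upper bound to paucity. H\"older's inequality is of no use here, because taking absolute values restores the diagonal solutions. We work with the solutions themselves. From a large family of non-diagonal solutions, Cauchy's inequality produces another one, with at most two more variables, in which a chosen set of variables has been duplicated. After $O(\log s)$ such reflections, most of the variables are copies of a single one and share a divisor $d$. The resulting congruences then contradict the size of the family. Repeated reflection of this kind is familiar from the study of graph norms (see \cite{CL2017}). The main difficulty here is to prevent the copies from cancelling.

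We collect two facts on congruences in \S2, and prove the mean value estimate in \S3. The reflection process is set up in \S4 and applied in \S5 to prove Theorem \ref{theorem1.2}. In \S6 we deduce the remaining statements and describe what is left open. Implicit constants may depend on $\bfk$, $s$ and $\eps$, and assertions containing $\eps$ are made for every $\eps>0$. We write $e(z)=e^{2\pi iz}$, and integrals over $\bfalp$ are taken over $[0,1)^t$. In \S\S2--5 we put
\[
k=k_1\qquad\text{and}\qquad\gamma(x)=(x^{k_1},\ldots,x^{k_t}).
\]

\section{Polynomial congruences}
Our first lemma splits a system of congruences into congruences between individual variables.

\begin{lemma}\label{lemma2.1}
Suppose that $k>4t$, and let $p>k_t$ be prime. Let the integers $x_i,x_i'$ $(1\le i\le t)$ all lie in one non-zero residue class modulo $p$. Suppose that $x_i\equiv x_i'\pmod{p^5}$ for each $i$, that $x_1,\ldots,x_t$ are distinct modulo $p^5$, and that
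\begin{equation}\label{2.1}
\gamma(x_1)+\ldots+\gamma(x_t)\equiv\gamma(x_1')+\ldots+\gamma(x_t')\pmod{p^k}.
\end{equation}
Then $x_i\equiv x_i'\pmod{p^{k-4t}}$ for $1\le i\le t$.
\end{lemma}

\begin{proof}
Let $\xi$ represent the common class modulo $p$. Put $u_i=x_i-\xi$ and $u_i'=x_i'-\xi$, and write $w_l=\sum_i(u_i^l-(u_i')^l)$. Let $\mu$ be the largest integer not exceeding $k$ for which $p^\mu$ divides all of $w_1,\ldots,w_t$, and suppose that $\mu<k$.

When $l>t$, the $l$-th power sum of $t$ variables is a polynomial in the first $t$ power sums. This polynomial has coefficients in $\mathbb Z[1/t!]$, and has no constant or linear terms because it is homogeneous of weight $l$. The first $t$ power sums of $\bfu$ and $\bfu'$ are divisible by $p$ and agree modulo $p^\mu$. Hence $p^{\mu+1}\mid w_l$ for $l>t$. On expanding \eqref{2.1} by the binomial theorem, we obtain
\[
\sum_{l=1}^t\binom{k_j}{l}\xi^{k_j-l}w_l\equiv0\pmod{p^{\mu+1}}\quad(1\le j\le t).
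\]
The determinant of the matrix $\bigl(\binom{k_j}{l}\bigr)_{j,l\le t}$ is $\prod_jk_j\prod_{i<j}(k_j-k_i)/\prod_ll!$, which is prime to $p$. So $p^{\mu+1}$ divides $w_1,\ldots,w_t$, contrary to the choice of $\mu$.

Thus $\mu=k$, and Newton's formulae give $\prod_j(z-x_j)\equiv\prod_j(z-x_j')\pmod{p^k}$ identically in $z$. Put $z=x_i$. No factor $x_i-x_j'$ with $j\ne i$ is divisible by $p^5$, and the lemma follows.
\end{proof}

When $1\le r\le t$, write
\[
J(z_1,\ldots,z_r)=\det\bigl(k_jz_i^{k_j-1}\bigr)_{1\le i,j\le r}.
\]
By Descartes' rule of signs, this determinant is non-zero when $z_1,\ldots,z_r$ are distinct and positive.

\begin{lemma}\label{lemma2.2}
Suppose that $1\le r\le t$ and $d^k\le X$. Fix signs $\epsilon_i=\pm1$ and integers $b_j$. Then the number of $\bfz\in[1,X]^r\cap\mathbb Z^r$ with $(J(\bfz),d)=1$ and
\[
\epsilon_1z_1^{k_j}+\ldots+\epsilon_rz_r^{k_j}\equiv b_j\pmod{d^k}\quad(1\le j\le r)
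\]
is $O(X^{r+\eps}d^{-rk})$.
\end{lemma}

\begin{proof}
Modulo a power of a prime $p$, a system of $r$ polynomial congruences in $r$ variables has at most as many solutions with Jacobian prime to $p$ as the product of its degrees (see \cite[Theorem 1]{Woo1996}). By the Chinese remainder theorem, $\bfz$ therefore lies in one of at most $(k_1\cdots k_r)^{\omega(d)}\ll d^\eps$ classes modulo $d^k$, where $\omega(d)$ is the number of primes dividing $d$.
\end{proof}

\section{Matrix-valued mean values}
This section is devoted to the following auxiliary estimate.

\begin{theorem}\label{theorem3.1}
Let $m\ge6$ be even, and suppose that $k\ge28m+4t$. Then for $2\le R\le X$ and $1\le u\le mt$, one has
\[
S_u(X,R)\ll X^u\bigl(R^{2k}\log X\bigr)^{2u}.
\]
\end{theorem}

We fix $m$ as in the theorem, and put
\[
h=k-4t,\quad\theta=\frac1{m-1},\quad\tau=\frac m{2m-2},\quad\kappa=\frac{m-1}{4m},\quad Z=256t^2+k_t.
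\]
When $M$ is a complex matrix and $a$ is a positive even integer, let
\[
\|M\|_a=\bigl(\tr\,(MM^*)^{a/2}\bigr)^{1/a}
\]
be its Schatten norm. When $M(\bfalp)=\sum_\bfn M_\bfn e(\bfn\cdot\bfalp)$ is a trigonometric polynomial with matrix coefficients, we define the norm
\[
\nm{M}_a=\Bigl(\int\|M(\bfalp)\|_a^{at}\d\bfalp\Bigr)^{1/(at)}.
\]
Write $M\preceq M'$ when $0\le M_\bfn\le M'_\bfn$ entry by entry for every $\bfn$. If the entries of the $M_\bfn$ are real, then orthogonality shows that $\nm{M}_a^{at}$ is a polynomial in them with non-negative coefficients. Hence
\begin{equation}\label{3.1}
M\preceq M'\quad\Longrightarrow\quad\nm{M}_a\le\nm{M'}_a.
\end{equation}

\begin{lemma}\label{lemma3.2}
Let $G$ and $H$ be matrices with the same number of columns, and put $A=G^*G$ and $B=H^*H$. Then
\[
\|GH^*\|_m^m\le(\tr A^m)^{1-\tau}\bigl(\tr\,(AB^{m-1})\bigr)^\tau.
\]
\end{lemma}

\begin{proof}
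The inequality of Lieb and Thirring states that $\tr\,(AB)^n\le\tr\,(A^nB^n)$ for positive semi-definite $A$, $B$ and natural numbers $n$ (see \cite[\S IX.2]{Bha1997}). Take orthonormal eigenbases $(a_i)$ and $(b_j)$ of $A$ and $B$, with eigenvalues $\lambda_i$ and $\mu_j$. Then
\[
\|GH^*\|_m^m=\tr\,(AB)^{m/2}\le\sum_{i,j}\lambda_i^{m/2}\mu_j^{m/2}|\langle a_i,b_j\rangle|^2.
\]
Since $\lambda^{m/2}\mu^{m/2}=(\lambda^m)^{1-\tau}(\lambda\mu^{m-1})^\tau$, the lemma follows from H\"older's inequality.
\end{proof}

Let $\calB(Y)$ be the set of squarefree positive integers up to $Y$ all of whose prime factors lie in $(Z,R]$. Given natural numbers $q_1$ and $q_2$, not necessarily coprime, let $F=F(\bfalp;Y,q_1,q_2)$ be the $q_1\times q_2$ matrix whose $(a,b)$ entry is
\[
\sum_{\substack{x\in\calB(Y),\ (x,q_1q_2)=1\\ x\equiv a\ ({\rm mod}\ q_1),\ x\equiv b\ ({\rm mod}\ q_2)}}e(\bfalp\cdot\gamma(x)).
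\]
We study the quantity
\[
U(Y,q_1,q_2)=Y^{-1/2}\nm{F}_{2m}.
\]
By transposition, it is symmetric in $q_1$ and $q_2$.

When $p$ is a prime with $Z<p\le R$ and $p\nmid q_1q_2$, write $F=G_p+H_p$, where $G_p$ contains the terms with $p\nmid x$ and $H_p$ those with $p\mid x$. The next lemma bounds the interaction of these two parts in terms of larger moduli.

\begin{lemma}\label{lemma3.3}
For such a prime $p$, one has
\begin{align*}
\nm{G_pH_p^*}_m\le Yp^{-1/2}U(Y/p,q_1,q_2)\Bigl(&tp\,U(Y,q_1p^5,q_2p^5)\\
&+p^6U(Y,q_1,q_2)^{1-\theta}U(Y,q_1p^h,q_2)^\theta\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
Abbreviate $G_p$ and $H_p$ to $G$ and $H$. In the sums defining $H$ we write $x=px'$. Multiplication by $p$ permutes the rows and the columns, and the substitution $\alpha_j\mapsto p^{k_j}\alpha_j$ preserves Haar measure. Thus \eqref{3.1} gives
\begin{equation}\label{3.2}
\nm{H}_{2m}\le(Y/p)^{1/2}U(Y/p,q_1,q_2).
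\end{equation}

Split $G$ as $\sum_\xi G^{(\xi)}$ according to the class $\xi$ of $x$ modulo $p^5$, and put $\phi_\xi=\|G^{(\xi)}H^*\|_m$. Each non-zero class modulo $p$ contains $p^4\ge t$ classes $\xi$. The sum of $\phi_\xi$ over these is at most $t$ times the largest term plus $p^4$ times the geometric mean of the $t$ largest terms. Hence, for every $\bfalp$,
\begin{equation}\label{3.3}
\|GH^*\|_m\le tp\max_\xi\phi_\xi+p^5\max_\bfxi\,(\phi_{\xi_1}\cdots\phi_{\xi_t})^{1/t},
\end{equation}
where $\bfxi$ runs over the $t$-tuples of distinct reduced classes modulo $p^5$ that are congruent to one another modulo $p$.

After reordering rows and columns and removing zero blocks, the matrix $\widehat F=F(\bfalp;Y,q_1p^5,q_2p^5)$ is block diagonal with blocks $G^{(\xi)}$. So H\"older's inequality for Schatten norms gives $\phi_\xi\le\|\widehat F\|_{2m}\|H\|_{2m}$. The $L^{mt}$-norm of the first term on the right of \eqref{3.3} is therefore at most
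\begin{equation}\label{3.4}
tp\,\nm{\widehat F}_{2m}\nm{H}_{2m}.
\end{equation}

For the second term, fix $\bfxi$, and put $A_i=(G^{(\xi_i)})^*G^{(\xi_i)}$ and $B=H^*H$. By Lemma \ref{lemma3.2} and H\"older's inequality,
\begin{equation}\label{3.5}
\int(\phi_{\xi_1}\cdots\phi_{\xi_t})^m\d\bfalp\le I_1^{1-\tau}I_2^\tau,
\end{equation}
where
\[
I_1=\int\prod_{i=1}^t\tr A_i^m\d\bfalp\qquad\text{and}\qquad I_2=\int\prod_{i=1}^t\tr\,(A_iB^{m-1})\d\bfalp.
\]
H\"older's inequality and \eqref{3.1} show that $I_1\le\nm{F}_{2m}^{2mt}$.

The entries of $A_i$ are sums of $e(\bfalp\cdot(\gamma(x_i')-\gamma(x_i)))$ over pairs with $x_i\equiv x_i'\pmod{q_1}$ and $x_i\equiv x_i'\equiv\xi_i\pmod{p^5}$. Every variable arising from $B$ is divisible by $p$. When $I_2$ is expanded by orthogonality, therefore, the only terms that contribute are those satisfying \eqref{2.1}. By Lemma \ref{lemma2.1}, these have $x_i\equiv x_i'\pmod{p^h}$ for each $i$. It follows that $I_2$ is unchanged when $A_i$ is replaced by $\widetilde G_i^*\widetilde G_i$, where $\widetilde G_i$ consists of the terms of
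\[
\widetilde F=F(\bfalp;Y,q_1p^h,q_2)
\]
with $x\equiv\xi_i\pmod{p^5}$. Now
\[
\tr\,(\widetilde G_i^*\widetilde G_iB^{m-1})\le\|\widetilde G_i\|_{2m}^2\|H\|_{2m}^{2m-2},
\]
and so H\"older's inequality and \eqref{3.1} give $I_2\le\nm{\widetilde F}_{2m}^{2t}\nm{H}_{2m}^{(2m-2)t}$.

We have $2(1-\tau)=1-\theta$, $2\tau/m=\theta$ and $(2m-2)\tau=m$. There are at most $p^{5t}$ tuples $\bfxi$, and $p^{5/m}\le p$. Thus \eqref{3.5} shows that the $L^{mt}$-norm of the second term on the right of \eqref{3.3} is at most
\[
p^6\nm{F}_{2m}^{1-\theta}\nm{\widetilde F}_{2m}^\theta\nm{H}_{2m}.
\]
The lemma follows on combining this with \eqref{3.2} and \eqref{3.4}.
\end{proof}

Put $W=R^k$. We call a triple $(Y,q_1,q_2)$ \emph{admissible} when
\[
\max\{q_1,q_2\}\le Y\le X\qquad\text{and}\qquad W^{-1}\le q_1/q_2\le W.
\]

\begin{lemma}\label{lemma3.4}
For every admissible triple, one has $U(Y,q_1,q_2)\le2W^2(q_1q_2)^{-\kappa}$.
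\end{lemma}

\begin{proof}
Let $\Lambda$ be the supremum of $(q_1q_2)^\kappa U(Y,q_1,q_2)$ over admissible triples. It is finite, since $X$ is fixed. Consider an admissible triple. By symmetry we may suppose that $q_1\le q_2$.

Suppose first that $Y<Wq_2$. Each row of $F$ then contains at most $2W^2$ terms, and each column at most $2W$ terms. So $F$ has operator norm at most $2W^{3/2}$ and rank at most $q_1$. Since $Y\ge q_1$ and $q_2\le Wq_1$, we obtain
\begin{equation}\label{3.6}
U(Y,q_1,q_2)\le2W^{3/2}q_1^{1/(2m)-1/2}=2W^{3/2}q_1^{-2\kappa}\le2W^2(q_1q_2)^{-\kappa}.
\end{equation}

Suppose next that $Y\ge Wq_2$. The entries of $FF^*$ are sums of $e(\bfalp\cdot(\gamma(x)-\gamma(y)))$ over pairs with $x\equiv y\pmod{q_2}$. The terms with $x=y$ form a constant diagonal matrix $D$ of order $q_1$ with entries at most $2Y/q_1$, whence $\nm{D}_m\le2Yq_1^{-4\kappa}$. When $x\ne y$, some prime divides exactly one of these squarefree numbers. Therefore
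\[
FF^*\preceq D+\sum_p(G_pH_p^*+H_pG_p^*),
\]
where the sum is over primes with $Z<p\le R$ and $p\nmid q_1q_2$. Since $\nm{F}_{2m}^2=\nm{FF^*}_m$, it follows from \eqref{3.1} that
\[
U(Y,q_1,q_2)^2\le2q_1^{-4\kappa}+2Y^{-1}\sum_p\nm{G_pH_p^*}_m.
\]

Both $p^5$ and $p^h$ are at most $W$, and $q_1\le q_2\le Y/W$. Hence all the triples occurring in Lemma \ref{lemma3.3} are admissible, and that lemma gives
\[
(q_1q_2)^{2\kappa}U(Y,q_1,q_2)^2\le2W+2\Lambda^2\sum_{p>Z}p^{-1/2}\bigl(tp^{1-10\kappa}+p^{6-h\kappa\theta}\bigr).
\]
Here $10\kappa>2$ because $m\ge6$, and $h\kappa\theta=h/(4m)\ge7$. The last sum is thus at most $2t\sum_{n>Z}n^{-3/2}\le4tZ^{-1/2}\le\frac14$. Together with \eqref{3.6}, this shows that
\[
\Lambda^2\le\max\{4W^4,\,2W+\tfrac12\Lambda^2\},
\]
and so $\Lambda\le2W^2$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem3.1}]
Put
\begin{equation}\label{3.7}
f(\bfalp)=\sum_{x\in\calA(X,R)}e(\bfalp\cdot\gamma(x)),
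\end{equation}
so that $S_u(X,R)=\int|f(\bfalp)|^{2u}\d\bfalp$. Each $x\in\calA(X,R)$ can be written as $nx'$, where $x'\in\calB(X/n)$ and $n$ is the product of a $Z$-smooth number and a squarefull number. The sum of $n^{-1/2}$ over all such $n\le X$ is $O(\log X)$. We apply \eqref{3.1} and the triangle inequality, then the substitution $\alpha_j\mapsto n^{k_j}\alpha_j$, and then Lemma \ref{lemma3.4} with $q_1=q_2=1$. This yields
\[
S_{mt}(X,R)^{1/(2mt)}\le\sum_n(X/n)^{1/2}U(X/n,1,1)\ll X^{1/2}R^{2k}\log X.
\]
The cases $u<mt$ follow by H\"older's inequality.
\end{proof}

\section{Reflecting non-diagonal solutions}
In this section we fix $s\ge2$ and numbers $\delta$ and $\sigma$ with $0<\delta<\sigma\le\frac12$. We abbreviate $\calA(X,R)$, $S_u(X,R)$ and $N_u(X,R)$ to $\calA$, $S_u$ and $N_u$, with $S_0=1$. We suppose that $X$ is sufficiently large, and that
\begin{align}
S_u&\le X^{u+\delta}\quad(0\le u\le3s),\label{4.1}\\
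N_u&\le X^{u-\sigma}\quad(1\le u<s).\label{4.2}
\end{align}

A \emph{family of order $u$} consists of a set of $2u$ \emph{positions}, signs $\epsilon_i=\pm1$ attached to them with $u$ of each kind, and a set $\calF$ of tuples $\bfz\in\calA^{2u}$. Each tuple is required to have pairwise distinct entries and to satisfy
\[
\sum_i\epsilon_i\gamma(z_i)=\mathbf0.
\]
The members of $\calF$ are non-diagonal solutions, so that $|\calF|\le N_u$. For $\Delta\ge0$, we say that the family \emph{has defect $\Delta$} when $|\calF|\ge X^{u-\Delta}$.

Given a set $T$ of positions, let $\calF_T$ be the projection of $\calF$ to the coordinates in $T$. Let $E_T(\calF)$ be the number of pairs $\bfa,\bfa'\in\calF_T$ with
\begin{equation}\label{4.3}
\sum_{i\in T}\epsilon_i\gamma(a_i)=\sum_{i\in T}\epsilon_i\gamma(a_i').
\end{equation}
If we sort the members of $\calF$ by the value of this sum, Cauchy's inequality gives $|\calF|^2\le E_T(\calF)S_{2u-|T|}$. When $u\le3s/2$, it therefore follows from \eqref{4.1} that
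\begin{equation}\label{4.4}
E_T(\calF)\ge|\calF|^2X^{|T|-2u-\delta}.
\end{equation}

We use this inequality in two ways. The first shows that, in a family of small defect, any set of fewer than $s$ coordinates is almost unconstrained.

\begin{lemma}\label{lemma4.1}
Let $\calF$ have order $u\le3s/2$ and defect $\Delta$, where $2\Delta+2\delta<\sigma$. Then whenever $1\le|T|<s$, one has
\[
|\calF_T|\ge X^{|T|-2\Delta-2\delta}.
\]
\end{lemma}

\begin{proof}
Write $\bfa_+$ and $\bfa_-$ for the parts of $\bfa$ at which the sign is $+1$ and $-1$. A pair satisfying \eqref{4.3} gives a solution $\bfx=(\bfa_+,\bfa_-')$, $\bfy=(\bfa_+',\bfa_-)$ of \eqref{1.1} in $|T|$ pairs of variables. Both $\bfa$ and $\bfa'$ have distinct entries, so this solution is diagonal only if $\bfa'$ is a permutation of $\bfa$. By \eqref{4.4} and \eqref{4.2}, we have
\[
X^{|T|-2\Delta-\delta}\le E_T(\calF)\le|T|!\,|\calF_T|+X^{|T|-\sigma}.
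\]
The lemma follows because $X$ is large.
\end{proof}

The second use of \eqref{4.4} constructs a new family from just over half of the coordinates of a given one.

\begin{lemma}\label{lemma4.2}
Let $\calF$ have order $u\le3s/2$ and defect $\Delta$, where $2\Delta+2\delta<\sigma$, and let $T$ be any set of $u+1$ positions. Then there are a set $I\subseteq T$ with $|I|\ge s$, and a family $\calF'$ of order $|I|$ and defect $2\Delta+2\delta$, with the following properties. The positions of $\calF'$ form two copies of $I$, and each member of $\calF'$ has the shape $(\bfa,\bfa')$ with $\bfa,\bfa'\in\calF_I$.
\end{lemma}

\begin{proof}
Colour the elements of $\calA$ independently at random, with one colour for each of the $2u$ positions. For some colouring, a proportion at least $(2u)^{-2u}$ of the members of $\calF$ have $z_i$ of colour $i$ for every $i$. We replace $\calF$ by a set of such members with
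\[
X^{u-\Delta}\ll|\calF|\le X^u.
\]
By \eqref{4.4}, there are $\gg X^{u+1-2\Delta-\delta}$ pairs $\bfa,\bfa'\in\calF_T$ satisfying \eqref{4.3}. At most $X^u$ of them have $\bfa=\bfa'$, and these are negligible since $2\Delta+\delta<1$. So there is a non-empty set $I\subseteq T$ such that, for $\gg X^{u+1-2\Delta-\delta}$ of the pairs, the set of $i$ with $a_i\ne a_i'$ is exactly $I$.

Let $\calF'$ be the set of restrictions of these pairs to the two copies of $I$. We give the first copy the signs $\epsilon_i$ and the second the signs $-\epsilon_i$. The signed sum of each member vanishes by \eqref{4.3}, and the colouring ensures that its entries are distinct. Each member arises from at most $X^{u+1-|I|}$ pairs. Thus $\calF'$ is a family of order $|I|$ with $|\calF'|\ge X^{|I|-2\Delta-2\delta}$. Finally, since $|\calF'|\le N_{|I|}$ and $2\Delta+2\delta<\sigma$, the hypothesis \eqref{4.2} forces $|I|\ge s$.
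\end{proof}

We call $\calF'$ a \emph{reflection of $\calF$ along $T$}, and we say that the positions in $T\setminus I$ are \emph{lost}. A reflection raises the order by at most one, and it never takes the order below $s$. This is what limits the number of lost positions in the next section.

\section{Exploiting a common factor}
We now prove Theorem \ref{theorem1.2}. Suppose that $k\ge\max\{k_0,8t\}$, with $k_0$ a large absolute constant. We establish \eqref{1.3} for $s\le tk/250$ by induction on $s$. As $N_s(X,R)$ is non-decreasing in $R$, we may take $R=X^\eta$ and reduce $\eta$ as needed.

Salberger and Wooley \cite[Theorem 5.2]{SW2010} show that, when $k$ is sufficiently large in terms of $s$, the single equation of degree $k$ has $O(X^{s-1/2})$ non-diagonal solutions in positive integers up to $X$. If $k_0$ is large enough, this settles all the cases $s\le200$.

Suppose then that $200<s\le tk/250$, and that \eqref{1.3} is known for smaller values of $s$. Then \eqref{4.2} holds for some $\sigma\in(0,\frac12]$, when $\eta$ is small and $X$ is large. Put
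\[
\delta=\frac\sigma{250sk},\qquad v=\lfloor s/4\rfloor,\qquad r=\min\{t,\lfloor s/8\rfloor\}.
\]
Since $k$ is large, in both cases of the minimum we have
\begin{equation}\label{5.1}
rk\ge250s.
\end{equation}
Let $m$ be the largest even integer not exceeding $k/56$. Then $k\ge28m+4t$ and $mt\ge tk/60\ge3s$. Taking $\eta<\delta/(12sk)$, we obtain \eqref{4.1} from Theorem \ref{theorem3.1}, and also $R\le X^{\delta/10}$. The results of \S4 are therefore available. We shall show that $N_s<X^{s-\delta}$ for all large $X$, and so we suppose, seeking a contradiction, that
\begin{equation}\label{5.2}
N_s\ge X^{s-\delta}.
\end{equation}

\begin{lemma}\label{lemma5.1}
Suppose that \eqref{5.2} holds. Then there are a family $\calF_0$ of order $s$ and defect $7\delta$, a set $V_0$ of $v$ positions, five further positions labelled $1,\ldots,5$, and integers $d_1,\ldots,d_5\in(X^\delta,X^{2\delta}]$, such that every $\bfz\in\calF_0$ has the following properties.
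\begin{enumerate}
\item[(i)] One has $d_g\mid z_g$ for $1\le g\le5$.
\item[(ii)] For any $r$ distinct positions $i_1,\ldots,i_r$ in $V_0$, the integer $J(z_{i_1},\ldots,z_{i_r})$ is prime to $d_1\cdots d_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The non-diagonal solutions in which some $x_i$ equals some $y_j$ number $O(XN_{s-1})=O(X^{s-\sigma})$. With $f$ as in \eqref{3.7}, those with a repeated variable on one side number
\[
\ll\int|f(2\bfalp)||f(\bfalp)|^{2s-2}\d\bfalp\le S_s^{1-1/(2s)}\le X^{s-1/2+\delta}.
\]
So the solutions with distinct entries form a family $\calF$ of order $s$ having at least $\frac34X^{s-\delta}$ members. Choose $V_0$ and the positions $1,\ldots,5$ arbitrarily, subject to being distinct.

For $\bfz\in\calF$, let $\Pi(\bfz)$ be the product of the numbers $|J(z_{i_1},\ldots,z_{i_r})|$ over all $r$-element subsets of $V_0$. This is a positive integer of size $X^{O(1)}$, and it depends only on the entries in $V_0$. Write $z_g=z_g^\flat z_g^\sharp$, where $z_g^\sharp$ is the largest divisor of $z_g$ prime to $\Pi(\bfz)$. Given the entries in $V_0$, the number of possibilities for $z_g^\flat$ is at most
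\[
X^\eps\prod_{p\mid\Pi(\bfz)}(1-p^{-\eps})^{-1}\ll X^{2\eps}.
\]
Hence the members of $\calF$ with $z_g^\sharp\le X^\delta$ project to $O(X^{v+2\delta})$ points in the coordinates $V_0\cup\{g\}$. If they formed a family of defect $2\delta$, then Lemma \ref{lemma4.1} would give at least $X^{v+1-6\delta}$ such points. So there are fewer than $X^{s-2\delta}$ of these members.

At least $\frac12X^{s-\delta}$ members of $\calF$ therefore have $z_g^\sharp>X^\delta$ for all $g\le5$. In each of them, the $R$-smooth number $z_g^\sharp$ has a divisor $d_g$ with $X^\delta<d_g\le RX^\delta$. There are at most $X^{11\delta/2}$ possibilities for $(d_1,\ldots,d_5)$, and the most frequent one gives the required family.
\end{proof}

Starting from $\calF_0$, we form families $\calF_1,\calF_2,\ldots$, where $\calF_{l+1}$ is a reflection of $\calF_l$ along a set $T_l$ to be specified. Let $u_l$ be the order of $\calF_l$. By Lemma \ref{lemma4.2}, we have $s\le u_l\le s+l$, and $\calF_l$ has defect
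\[
\Delta_l=(9\cdot2^l-2)\delta.
\]
We shall use only indices with $2^l\le12s$. Since $s>200$, these satisfy
\begin{equation}\label{5.3}
l\le s/16\qquad\text{and}\qquad2\Delta_l+2\delta\le216s\delta<\sigma,
\end{equation}
so that Lemmas \ref{lemma4.1} and \ref{lemma4.2} apply to each of the families $\calF_l$.

The number of positions lost in passing from $\calF_l$ to $\calF_{l+1}$ is $u_l+1-u_{l+1}$. Hence
\begin{equation}\label{5.4}
\text{the first $l$ reflections lose $s+l-u_l\le l$ positions in total.}
\end{equation}

We keep track of two kinds of positions. A position has \emph{type $g$} if it descends by repeated copying from the position $g$ of $\calF_0$. By Lemma \ref{lemma5.1}(i), all entries at positions of type $g$ are divisible by $d_g$. We also define sets $V_l$ inductively. We always arrange that $V_l\subseteq T_l$, and we let $V_{l+1}$ consist of the first copies of those positions of $V_l$ that are not lost. In any member of $\calF_l$, the entries in $V_l$ come from a single member of $\calF_0$. So $V_l$ inherits the property in Lemma \ref{lemma5.1}(ii), and \eqref{5.4} shows that $|V_l|\ge v-l$.

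\begin{lemma}\label{lemma5.2}
The sets $T_l$ can be chosen so that, for some $g\le5$ and some $n$ with $2^n\le12s$, fewer than $s$ of the positions of $\calF_n$ fail to have type $g$.
\end{lemma}

\begin{proof}
For $0\le l\le3$, let $T_l$ contain $V_l$ and every position having one of the five types. This is possible, as there are at most $v+40\le s$ such positions. By \eqref{5.4}, these four reflections lose at most four positions. So there is a type $g$ that suffers no loss. Let $b_l$ be the number of positions of type $g$ in $\calF_l$, so that $b_4=16$.

For $l\ge4$, and for as long as $b_l\le3s/4$, let $T_l$ contain $V_l$ and all positions of type $g$. This is possible because $v+3s/4\le s$. By \eqref{5.4} we have $b_{l+1}\ge2(b_l-l-1)$, and it follows by induction that
\[
b_l\ge2^{l-2}+2l+4.
\]
Thus $2^l\le3s$ whenever such a step is taken, and we reach a first index $L$ with $b_L>3s/4$. This index satisfies $2^L\le6s$.

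Finally, let $T_L$ contain $V_L$ and at least $3s/4$ positions of type $g$, as it may since $v+\lceil3s/4\rceil\le s+1$. Put $n=L+1$. Then $2^n\le12s$, and \eqref{5.4} gives $b_n\ge2(3s/4-n)$. By \eqref{5.3}, the number of positions of $\calF_n$ not of type $g$ is
\[
2u_n-b_n\le2(s+n)-2(3s/4-n)=s/2+4n\le3s/4.\qedhere
\]
\end{proof}

We can now finish the proof of Theorem \ref{theorem1.2}. With $g$ and $n$ as in Lemma \ref{lemma5.2}, put $d=d_g$, and let $T$ be the set of positions of $\calF_n$ not of type $g$. Then $V_n\subseteq T$, and $|V_n|\ge v-s/16\ge r$. Since $1\le|T|<s$, Lemma \ref{lemma4.1} and \eqref{5.3} give
\begin{equation}\label{5.5}
|(\calF_n)_T|\ge X^{|T|-216s\delta}.
\end{equation}

On the other hand, the entries outside $T$ are divisible by $d$, so every element of $(\calF_n)_T$ satisfies
\[
\sum_{i\in T}\epsilon_iz_i^{k_j}\equiv0\pmod{d^k}\quad(1\le j\le r).
\]
Choose $r$ positions in $V_n$, and fix the entries at the other positions of $T$. The Jacobian of the $r$ chosen entries is prime to $d$, and $d^k\le X^{2k\delta}\le X$. From Lemma \ref{lemma2.2} and \eqref{5.1}, we obtain
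\[
|(\calF_n)_T|\ll X^{|T|+\eps}d^{-rk}\le X^{|T|-250s\delta+\eps}.
\]
This contradicts \eqref{5.5} when $X$ is large. So \eqref{5.2} is false, and the induction is complete. The asymptotic formula for $S_s(X,R)$ follows, because there are $s!\,|\calA|^s+O(X^{s-1})$ diagonal solutions. This proves Theorem \ref{theorem1.2}.

\section{Corollaries and further problems}
Deleting equations from \eqref{1.1} can only increase the number of non-diagonal solutions. This allows us to remove the hypothesis $k_1\ge8t$.

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Suppose that $1\le s\le cK^*$, and let $r$ attain the maximum in \eqref{1.2}. Retain only the $t'=\lceil r/16\rceil$ equations of largest degree, and let $k'$ be the least of their degrees. Then $k'\ge k_{t+1-r}+r-t'$, and so
\[
t'k'\ge K^*/16\ge s/(16c).
\]
If $t'\ge2$, then $r\ge16t'-15$, whence $k'\ge15t'-14\ge8t'$. If $t'=1$, then $k'\ge1/(16c)\ge8$ when $c$ is small. In either case $k'\ge8t'$, and consequently $(k')^2\ge8t'k'\ge1/(2c)$. For a sufficiently small absolute constant $c$, we therefore have $k'\ge k_0$ and $s\le t'k'/250$. Theorem \ref{theorem1.2} now applies to the retained equations.
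\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.3}]
Take $r=\lceil t/2\rceil$ in \eqref{1.2}. Then $k_{t+1-r}$ is at least the mean $K/t$ of the exponents, so that $K^*\ge K/2$. Since $|\calA(X,X^\eta)|\gg X$, the first assertion follows from Theorem \ref{theorem1.1}. For the second, note that the left hand sides of \eqref{1.1} take $O(X^K)$ values. Cauchy's inequality then gives $S_s(X,R)\gg X^{2s-K}$, while only $O(X^s)$ solutions are diagonal.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.4}]
The upper bounds are trivial. For the lower bounds, put $\calA=\calA(X,X^\eta)$. By Theorem \ref{theorem1.1} or Theorem \ref{theorem1.2}, all but $O(X^{s-\sigma})$ of the tuples $\bfx\in\calA^s$ occur in no non-diagonal solution with variables in $\calA$. At most $s!$ of the remaining tuples give the same vector of power sums. Hence there are $\gg|\calA|^s\gg X^s$ distinct vectors. The first assertion follows on taking $t=1$ and $X=(N/s)^{1/k}$.
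\end{proof}

Our results fall short of the expected truth in three respects.

First, the variables must be smooth. The factor $R^{2k}$ in Theorem \ref{theorem3.1} is ruinous unless $R$ is a small power of $X$, and Lemma \ref{lemma5.1} needs divisors of a prescribed small size. We therefore prove nothing new about the number of non-diagonal solutions in unrestricted variables. In particular, the problems of \cite[\S5]{Woo2021} are answered here only for smooth variables and large degree.

Second, one expects paucity for all $s<K$. The constant $1/250$ can certainly be improved. However, the argument of \S3 has to enlarge two moduli in order to gain from one of them, and we do not see how it could pass $s=k/2$ for a single equation.

Third, $K^*$ can be smaller than $K$ by a factor of order $\log t$, as happens when $k_{t+1-r}$ is about $k_t/r$. This loss arises because Lemma \ref{lemma2.1} uses every congruence to the same modulus. It would be interesting to replace $K^*$ by $K$ in Theorem \ref{theorem1.1}.

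\begin{thebibliography}{99}

\bibitem{Bha1997}
R. Bhatia, \emph{Matrix analysis}, Graduate Texts in Mathematics 169, Springer, New York, 1997.

\bibitem{BDG2016}
J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BR2012}
J. Br\"udern and O. Robert, \emph{A paucity estimate related to Newton sums of odd degree}, Mathematika \textbf{58} (2012), 225--235.

\bibitem{CD2026}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{CL2017}
D. Conlon and J. Lee, \emph{Finite reflection groups and graph norms}, Adv. Math. \textbf{315} (2017), 130--165.

\bibitem{EG1980}
P. Erd\H{o}s and R. L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monographies de L'Enseignement Math\'ematique 28, Geneva, 1980.

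\bibitem{EM1938}
P. Erd\H{o}s and K. Mahler, \emph{On the number of integers which can be represented by a binary form}, J. London Math. Soc. \textbf{13} (1938), 134--139.

\bibitem{Har1999}
A. Harcharras, \emph{Fourier analysis, Schur multipliers on $S^p$ and non-commutative $\Lambda(p)$-sets}, Studia Math. \textbf{137} (1999), 203--260.

\bibitem{SW2010}
P. Salberger and T. D. Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. London Math. Soc. (2) \textbf{82} (2010), 317--342.

\bibitem{Vau1989}
R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{VW1997}
R. C. Vaughan and T. D. Wooley, \emph{A special case of Vinogradov's mean value theorem}, Acta Arith. \textbf{79} (1997), 193--204.

\bibitem{Woo1992}
T. D. Wooley, \emph{Large improvements in Waring's problem}, Ann. of Math. (2) \textbf{135} (1992), 131--164.

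\bibitem{Woo1994}
T. D. Wooley, \emph{Quasi-diagonal behaviour in certain mean value theorems of additive number theory}, J. Amer. Math. Soc. \textbf{7} (1994), 221--245.

\bibitem{Woo1996}
T. D. Wooley, \emph{A note on simultaneous congruences}, J. Number Theory \textbf{58} (1996), 288--297.

\bibitem{Woo2019}
T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem{Woo2021}
T. D. Wooley, \emph{Paucity problems and some relatives of Vinogradov's mean value theorem}, arXiv:2107.12238.

\bibitem{Woo2026a}
T. D. Wooley, \emph{Strong paucity in the Br\"udern-Robert Diophantine system}, arXiv:2601.05121.

\bibitem{Woo2026b}
T. D. Wooley, \emph{The main conjecture for a Vinogradov subsystem}, arXiv:2610.05515.

\end{thebibliography}
\end{document}
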